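\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{setting*}{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\mix}{\mu_{\mathrm{mix}}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bTb}{\overline{\mathbf{T}}{}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cTb}{\overline{\mathcal{T}}}
\newcommand{\CP}{C_{\mathrm{P}}}
\newcommand{\CLS}{C_{\mathrm{LS}}}
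\newcommand{\CI}{C_{\mathrm{Iso}}}
\newcommand{\eps}{\varepsilon}

\title[From concentration to log-Sobolev inequalities]{Mixtures turn concentration of measure into isoperimetric, log-Sobolev and transportation inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a mixture inherits isoperimetric, log-Sobolev and transportation inequalities from its components as soon as the mixing measure is concentrated at the scale on which the components vary. The family may have infinite diameter, and the mixing measure need not satisfy any Poincar\'e inequality. In particular, if $\mu$ satisfies $\bT_1$ on $\RR^d$ with constant $K^2$, then $\mu*N(0,\sigma^2\mathrm{Id})$ satisfies the Gaussian isoperimetric and log-Sobolev inequalities with dimension-free constants for every $\sigma>K$. The threshold and the rate of blow-up are optimal. As an application, the Gaussian moment bounds for polynomials of arbitrary degree hold for every random vector with subgaussian concentration of Lipschitz functions.
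\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Goal and motivation}

Four standard ways of comparing a probability measure with a Gaussian form a chain:
\[
\text{Gaussian isoperimetry}\ \Longrightarrow\ \text{log-Sobolev}\ \Longrightarrow\ \bT_2\ \Longrightarrow\ \bT_1 .
\]
The last property amounts to subgaussian concentration of Lipschitz functions. It is robust: it survives conditioning on a set of measure one half and arbitrary bounded displacements of mass, and discrete measures may have it. The other three tensorize and give much finer information, but one gap in the support destroys them. The classical way back from concentration to the top of the chain requires a lower bound on curvature.

Chafa\"i and Malrieu \cite{CM} asked when such inequalities pass from the components of a mixture to the mixture. The dimension-free answers known to us are of two kinds. Either the components lie within bounded distance of each other, at least on average, or the mixing measure satisfies a Poincar\'e or log-Sobolev inequality itself. The first assumption excludes mixing measures that are spread out in many directions. The second assumes of the mixing measure the kind of inequality that one wants to prove.

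We show that both can be replaced by \emph{concentration of the mixing measure}, and that some such assumption is necessary. It follows that Gaussian noise reverses the whole chain above, with no curvature assumption and with constants independent of the dimension.

This section describes earlier work and summarizes the results. Definitions and precise statements are in Section~\ref{sec:results}, proofs in Sections~\ref{sec:iso}--\ref{sec:transport}, and examples showing sharpness in Appendix~\ref{sec:examples}.

\subsection{Mixtures}

We use the following notation throughout.

\begin{setting*}
$(\Theta,\mathfrak M,m)$ is a probability space and $\{\mu_\theta\}_{\theta\in\Theta}$ is a Markov kernel from $\Theta$ to a measurable space $E$. We call $m$ the mixing measure and $\mu_\theta$ the components, and we put
\[
\mix=\int_\Theta\mu_\theta\,dm(\theta),\qquad Pf(\theta)=\mu_\theta(f)=\int_E f\,d\mu_\theta .
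\]
\end{setting*}

Write $\gamma_t=N(0,t\,\mathrm{Id})$. The convolution $\mu*\gamma_{\sigma^2}$ is the mixture with $m=\mu$ and $\mu_\theta=N(\theta,\sigma^2\mathrm{Id})$. More generally, the law at time $t$ of a Markov process is a mixture of transition probabilities, and the mixing measure is the initial law. In every case
\begin{equation}\label{eq:decomp}
\Ent_{\mix}(f)=\int_\Theta\Ent_{\mu_\theta}(f)\,dm(\theta)+\Ent_m(Pf),
\end{equation}
and the same identity holds for the variance.

\subsection{State of the art}

Zimmermann \cite{Z} proved the log-Sobolev inequality for $\mu*\gamma_{\sigma^2}$ when $\mu$ has compact support, and Bardet, Gozlan, Malrieu and Zitt \cite{BGMZ} studied the dependence on the dimension. Wang and Wang \cite{WW} allowed the norm $|x|$ to have subgaussian tails with a parameter $K<\sigma$. Block, Jia, Polyanskiy and Rakhlin \cite{BJPR} showed that the inequality can fail for $K>\sigma$.

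Chen, Chewi and Niles-Weed \cite{CCN} proved that the Poincar\'e and log-Sobolev inequalities pass to a general mixture, with dimension-free constants, if for some $\lambda>1$
\begin{equation}\label{eq:CCN}
\iint\bigl(1+\chi^2(\mu_\theta\Vert\mu_{\theta'})\bigr)^\lambda\,dm(\theta)\,dm(\theta')\le M .
\end{equation}
Adamczak, Kutek and Strzelecki \cite{AKS}, whose article is our starting point, treated transportation inequalities. They proved that $\bT_2$ passes to the mixture when $\chi^2(\mu_\theta\Vert\mu_{\theta'})$ is uniformly bounded. They obtained similar results for $\bT_c$ and for the weak inequality $\bTb_2^-$, and left the case of $\bTb_2^+$ open.

These criteria measure the distance between two \emph{independent} components. If $\mu$ is the standard Gaussian measure conditioned on a set of measure $1/2$, that distance is of order $\sqrt d$, and $M$ in \eqref{eq:CCN} is at least exponential in $d$. Two-scale criteria \cite{OR,Sri} avoid this loss, but they start from a functional inequality for $m$, which this $\mu$ need not satisfy.

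A separate line of work derives functional inequalities from concentration under a lower curvature bound. Wang \cite{W} combined his Harnack inequality with exponential integrability. E.~Milman \cite{Mil} proved the dimension-free equivalence of concentration and isoperimetry. Other proofs are due to Ledoux \cite{Led} and, for the log-Sobolev inequality, to Gozlan, Roberto and Samson \cite{GRS}. We borrow from \cite{W,Led} the idea of playing a Harnack-type inequality against concentration. In those works the measure is invariant under the semigroup and satisfies the curvature bound. The measures $\mu*\gamma_{\sigma^2}$ admit in general no such lower bound.

\subsection{Overview of new results}

The first theorem is stated precisely, and for more general components, in Theorem~\ref{thm:iso} and Corollary~\ref{cor:gauss}.

\begin{maintheorem}[Gaussian noise turns concentration into isoperimetry]\label{main1}
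Let $\mu$ be a probability measure on $\RR^d$ satisfying $\bT_1$ with constant $K^2$. If $\sigma>K$, then $\mu*\gamma_{\sigma^2}$ satisfies the Gaussian isoperimetric, log-Sobolev and $\bT_2$ inequalities with constant
\[
\frac{C\sigma^2}{(1-K/\sigma)^2},
\]
where $C$ is universal. If $\sigma=K$, it satisfies the Poincar\'e inequality with constant $C\sigma^2$.
\end{maintheorem}

We complement this as follows:
\begin{itemize}
\item the threshold and the order of blow-up are optimal (Proposition~\ref{prop:sharp}), and concentration is necessary in the sense of Remark~\ref{rem:necessary};
\item along the heat flow the four properties in the chain become equivalent (Corollary~\ref{cor:collapse});
\item the Gaussian case of Milman's theorem, with its sharp threshold, extends from invariant measures to diffusions started from any concentrated law (Corollary~\ref{cor:diffusion});
\item the polynomial inequalities of Adamczak and Wolff \cite{AW} need only concentration (Corollary~\ref{cor:poly}).
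\end{itemize}

The second theorem makes no Gaussian assumption on the components. It replaces the divergence from a typical component in \eqref{eq:CCN} by the divergence from the \emph{nearest} member of a large set of components. See Theorem~\ref{thm:fact}.

\begin{maintheorem}[entropy factorization]\label{main2}
Let $\alpha,\lambda>1$. Suppose that for every $U\subset\Theta$ with $m(U)\ge1/4$,
\[
\int_\Theta\exp\Bigl(\lambda\inf_{\theta'\in U}D_\alpha(\mu_\theta\Vert\mu_{\theta'})\Bigr)\,dm(\theta)\le M,
\]
where $D_\alpha$ is the R\'enyi divergence. Then for all $f\ge0$,
\[
\Ent_{\mix}(f)\le C(\alpha,\lambda,M)\int_\Theta\Ent_{\mu_\theta}(f)\,dm(\theta).
\]
\end{maintheorem}

Since the same function appears on both sides, this transfers log-Sobolev inequalities restricted to any class of functions. It transfers transportation inequalities too; see Theorem~\ref{thm:transport}.

\begin{maintheorem}[transportation inequalities]\label{main3}
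Under the assumption of Theorem~\ref{main2}, each of $\bT_c$, $\bTb_c^-$ and $\bTb_c^+$ passes from the components to the mixture, for every convex cost $c$ satisfying the growth condition \eqref{eq:growth}.
\end{maintheorem}

Together with Proposition~\ref{prop:plus}, this answers the question on $\bTb_2^+$ raised at the end of \cite[Section~2.3]{AKS}. We do not optimize numerical constants, and we do not claim to improve those of \cite{CCN,AKS} for bounded families.

\section{Results}\label{sec:results}

\subsection{Basic definitions}

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $I=\varphi\circ\Phi^{-1}$. For a Borel probability measure $\mu$ on a metric space put
\[
\mu^+(A)=\liminf_{r\to0^+}\frac{\mu(A^r)-\mu(A)}{r},
\]
where $A^r$ is the open $r$-neighbourhood of $A$. Write $H$ for relative entropy and $W_1,W_2$ for the Wasserstein distances. We denote by $\CI,\CLS,\CP,C_{\bT_2},C_{\bT_1}$ the best constants in
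\begin{gather*}
I(\mu(A))\le\sqrt{\CI}\,\mu^+(A),\\
\Ent_\mu(f^2)\le2\CLS\int|\nabla f|^2d\mu,\qquad \Var_\mu(f)\le\CP\int|\nabla f|^2d\mu,\\
W_2(\nu,\mu)^2\le2C_{\bT_2}H(\nu|\mu),\qquad W_1(\nu,\mu)^2\le2C_{\bT_1}H(\nu|\mu).
\end{gather*}
For measures with a smooth positive density on $\RR^d$, or on a complete Riemannian manifold, it is classical \cite{BL,OV,BGL} that
\begin{equation}\label{eq:chain}
C_{\bT_1}\le C_{\bT_2}\le\CLS\le\CI .
\end{equation}
Cheeger's inequality states that $\CP\le4/h^2$ if $\mu^+(A)\ge h\min\{\mu(A),1-\mu(A)\}$ for all $A$.

Let $K>0$ and $B\ge1$. A Borel probability measure $m$ on a metric space is \emph{$(K,B)$-concentrated} if every $1$-Lipschitz function $u$ is integrable and
\[
m\bigl(u\ge m(u)+r\bigr)\le B e^{-r^2/(2K^2)},\qquad r\ge0 .
\]
By \cite{BG}, $C_{\bT_1}(m)\le K^2$ if and only if $m(e^{s(u-m(u))})\le e^{K^2s^2/2}$ for all such $u$ and all $s\in\RR$. In that case $m$ is $(K,1)$-concentrated.

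\subsection{Isoperimetry and Gaussian convolutions}

In this subsection $(\Theta,\rho)$ and $E$ are metric spaces with their Borel $\sigma$-fields. We assume that for some $S,\sigma>0$, all $\theta,\theta'\in\Theta$ and all Borel sets $A\subset E$,
\begin{gather}
\CI(\mu_\theta)\le S^2,\label{eq:a}\\
\mu_\theta(A)\le\Phi\bigl(\Phi^{-1}(\mu_{\theta'}(A))+\rho(\theta,\theta')/\sigma\bigr).\label{eq:b}
\end{gather}
The second condition says that $\mu_\theta$ and $\mu_{\theta'}$ are at least as hard to tell apart as two Gaussians of variance $\sigma^2$ whose means are $\rho(\theta,\theta')$ apart.

\begin{theorem}[main result: isoperimetry for mixtures]\label{thm:iso}
Assume \eqref{eq:a} and \eqref{eq:b}, and let $m$ be $(K,B)$-concentrated with $K\le\sigma$. Let $A$ be a Borel set with $a=\min\{\mix(A),1-\mix(A)\}>0$. Then
\[
\mix^+(A)\ge\frac{a}{250B^3S}\Bigl(1+\Bigl(1-\frac K\sigma\Bigr)\sqrt{\log(1/a)}\Bigr).
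\]
In particular, if $K<\sigma$, then $\CI(\mix)\le\bigl(360B^3S/(1-K/\sigma)\bigr)^2$.
\end{theorem}

\begin{corollary}\label{cor:gauss}
Let $\mu$ be a $(K,B)$-concentrated measure on $\RR^d$. Then
\begin{align*}
\CLS(\mu*\gamma_{\sigma^2})\le\CI(\mu*\gamma_{\sigma^2})&\le\Bigl(\frac{360B^3\sigma}{1-K/\sigma}\Bigr)^2&&\text{if }\sigma>K,\\
\CP(\mu*\gamma_{\sigma^2})&\le(500B^3\sigma)^2&&\text{if }\sigma\ge K.
\end{align*}
\end{corollary}

For example, start from any measure satisfying $\bT_1$ with constant $K_0^2$, multiply it by a density bounded by $L$, and move each point by at most $R$. The result is $(K,B)$-concentrated for every $K>K_0$, with $B$ depending only on $K_0,K,L,R$. Starting from a Dirac mass gives the compactly supported measures.

\begin{proposition}[sharpness]\label{prop:sharp}
Let $\mu$ range over the measures on $\RR$ with $C_{\bT_1}(\mu)\le K^2$. If $K>1$, then $\sup_\mu\CP(\mu*\gamma_1)=\infty$. If $K=1$, then $\sup_\mu\CLS(\mu*\gamma_1)=\infty$. If $K<1$, then $\sup_\mu\CLS(\mu*\gamma_1)\ge cK^2/(1-K)^2$ with a universal $c>0$.
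\end{proposition}

\begin{remark}[necessity]\label{rem:necessary}
Suppose that for some $\sigma$ and $C$, every family on $\RR$ satisfying \eqref{eq:a} and \eqref{eq:b} with $S=\sigma$ has $\CLS(\mix)\le C$. Take $\mu_\theta=N(u(\theta),\sigma^2)$ with $u$ $1$-Lipschitz. The Herbst argument gives $m(e^{s(u-m(u))})\le e^{Cs^2/2}$, so $m$ is $(\sqrt C,1)$-concentrated. Thus the mixing measures that transfer the log-Sobolev inequality for all such families, at some scale $\sigma$, are exactly the concentrated ones.
\end{remark}

For each of the four constants $C_\bullet$ in \eqref{eq:chain} put $\tau_\bullet(\mu)=\inf_{t>0}\{t+C_\bullet(\mu*\gamma_t)\}$.

\begin{corollary}\label{cor:collapse}
For every $d$ and every probability measure $\mu$ on $\RR^d$,
\[
\tau_{\bT_1}(\mu)\le\tau_{\bT_2}(\mu)\le\tau_{\mathrm{LS}}(\mu)\le\tau_{\mathrm{Iso}}(\mu)\le3\cdot10^6\,\tau_{\bT_1}(\mu).
\]
\end{corollary}

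\begin{corollary}\label{cor:diffusion}
Let $(P_t)$ be the semigroup generated by $\Delta-\nabla V\cdot\nabla$ on a complete connected Riemannian manifold, where $V$ is smooth and $\mathrm{Ric}+\nabla^2V\ge-\kappa$ for some $\kappa\ge0$. Put
\[
\sigma_t^2=\frac{1-e^{-2\kappa t}}{\kappa},\qquad S_t^2=\frac{e^{2\kappa t}-1}{\kappa},
\]
both being $2t$ if $\kappa=0$. If $\mu$ is $(K,B)$-concentrated and $\sigma_t>K$, then
\[
\CI(\mu P_t)\le\bigl(360B^3S_t/(1-K/\sigma_t)\bigr)^2 .
\]
\end{corollary}

Such a $t$ exists exactly when $\kappa K^2<1$. For the invariant measure $\mu=\mu P_t$ we recover the Gaussian case of \cite{Mil}, with the same threshold.

The last application involves no noise in its statement. Let $T$ be a tensor of order $k$ and let $\mathcal J=\{J_1,\dots,J_l\}$ be a partition of $\{1,\dots,k\}$. Define
\[
\|T\|_{\mathcal J}=\sup\Bigl\{\sum_{\mathbf i}T_{\mathbf i}\prod_{j=1}^lx^{(j)}_{\mathbf i_{J_j}}:\ |x^{(1)}|,\dots,|x^{(l)}|\le1\Bigr\},
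\]
where $x^{(j)}$ is indexed by the coordinates in $J_j$ and $|\cdot|$ is the Euclidean norm.

\begin{corollary}\label{cor:poly}
Let $X=(X_1,\dots,X_N)$, where the $X_i$ are independent random vectors of arbitrary dimensions, each with a $(K,B)$-concentrated law. For every polynomial $f$ of degree at most $D$ and every $r\ge2$,
\begin{equation}\label{eq:poly}
\|f(X)-\EE f(X)\|_r\le C_D\sum_{k=1}^D\sum_{\mathcal J}(B^3K)^k\,r^{|\mathcal J|/2}\,\|\EE\nabla^kf(X)\|_{\mathcal J},
\end{equation}
where $\mathcal J$ runs over the partitions of $\{1,\dots,k\}$ and $C_D$ depends only on $D$.
\end{corollary}

For Gaussian vectors this bound is sharp up to $C_D$ \cite{Lat,AW}. It was proved in \cite{AW} in two separate settings: under a Sobolev-type inequality implied by the log-Sobolev inequality, and for independent subgaussian coordinates. Under concentration alone, the case of quadratic forms is in \cite{Ad}.

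\subsection{Entropy factorization}

We return to general $\Theta$ and $E$. For $\alpha>1$ let
\[
D_\alpha(\nu\Vert\nu')=\frac1{\alpha-1}\log\int\Bigl(\frac{d\nu}{d\nu'}\Bigr)^\alpha d\nu',
\]
with the value $+\infty$ if $\nu\not\ll\nu'$. Thus $D_2=\log(1+\chi^2)$. By analogy with Talagrand's convex distance, for $U\in\mathfrak M$ set
\[
\Delta_U(\theta)=\inf_\pi D_\alpha\Bigl(\mu_\theta\Big\Vert\int\mu_{\theta'}\,d\pi(\theta')\Bigr),
\]
where $\pi$ runs over the probability measures with $\pi(U)=1$. Our hypothesis is
\begin{equation}\label{eq:C}
\int_\Theta e^{\lambda\Delta_U}\,dm\le M\qquad\text{whenever }m(U)\ge\tfrac14,
\end{equation}
where the integral is an upper integral. The hypothesis of Theorem~\ref{main2} implies \eqref{eq:C}. So does \eqref{eq:CCN}, with $\alpha=2$ and $4M$ in place of $M$, because an infimum over $U$ is at most an average over $U$.

\begin{theorem}[main result: factorization]\label{thm:fact}
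Assume \eqref{eq:C} with $\alpha,\lambda>1$, and put $p=\alpha/(\alpha-1)$. Then for all $g\in L^2(\mix)$ and all nonnegative $f\in L^1(\mix)$,
\begin{align}
\Var_{\mix}(g)&\le\Lambda_0\int_\Theta\Var_{\mu_\theta}(g)\,dm(\theta),\label{eq:varfact}\\
\Ent_{\mix}(f)&\le\Lambda_1\int_\Theta\Ent_{\mu_\theta}(f)\,dm(\theta),\label{eq:entfact}
\end{align}
where
\[
\Lambda_0=\begin{cases}2^{2p+11}M^{2/\lambda}&\text{if }\alpha<2,\\ 9M^{1/\lambda}&\text{if }\alpha\ge2,\end{cases}
\qquad
\Lambda_1=\frac{41\lambda}{\lambda-1}\,(p+\log M)\,\Lambda_0 .
\]
\end{theorem}

The theorem is false for $\lambda<1$ (Remark~\ref{rem:lambda}). By \eqref{eq:decomp}, inequality \eqref{eq:entfact} is a strong data processing inequality in the sense of \cite{AG}.

Suppose that all components satisfy $\Ent_{\mu_\theta}(f)\le\mu_\theta(\Gamma_f)$ for $f$ in some class, where the function $\Gamma_f\ge0$ does not depend on $\theta$. Then $\Ent_{\mix}(f)\le\Lambda_1\mix(\Gamma_f)$ on the same class. This covers the log-Sobolev inequality and its modified, convex and concave versions. In the same way \eqref{eq:varfact} transfers Poincar\'e inequalities.

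\begin{corollary}\label{cor:metric}
Let $(\Theta,\rho)$ be a metric space and let $m$ be $(K,B)$-concentrated. Suppose that for some $\alpha>1$, $b\ge0$ and $\sigma^2>\alpha K^2$,
\begin{equation}\label{eq:renyi}
D_\alpha(\mu_\theta\Vert\mu_{\theta'})\le b+\frac{\alpha\,\rho(\theta,\theta')^2}{2\sigma^2},\qquad\theta,\theta'\in\Theta .
\end{equation}
Then \eqref{eq:varfact} and \eqref{eq:entfact} hold with constants depending only on $\alpha,b,B$ and $K/\sigma$.
\end{corollary}

By Taylor's formula, \eqref{eq:renyi} holds with $b=0$ and every $\alpha>1$ for an exponential family indexed by $\RR^d$ whose log-partition function has Hessian at most $\sigma^{-2}\mathrm{Id}$. For such families the condition is again $K<\sigma$. One example, with $\sigma=1$, is the family of product measures on $\{-1,1\}^d$ with external field $\theta$.

\subsection{Transportation inequalities}

Now let $E=\RR^d$, and assume that $\mix$ and all components have a finite first moment. Let $c\colon\RR^d\to[0,\infty)$ be even and convex, with $c(0)=0$ and $c(x)\to\infty$ as $|x|\to\infty$. Assume that for some $q>1$
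\begin{equation}\label{eq:growth}
c(sx)\le s^qc(x),\qquad s\ge1,\ x\in\RR^d .
\end{equation}
Taking infima over couplings of $X\sim\nu$ and $Y\sim\mu$, put
\[
\cT_c(\nu,\mu)=\inf\EE\,c(X-Y),\qquad\cTb_c(\mu|\nu)=\inf\EE\,c\bigl(X-\EE[Y|X]\bigr).
\]
The measure $\mu$ satisfies $\bT_c$, $\bTb_c^-$ or $\bTb_c^+$ with constant $C$ if, respectively, $\cT_c(\nu,\mu)$, $\cTb_c(\mu|\nu)$ or $\cTb_c(\nu|\mu)$ is at most $C\,H(\nu|\mu)$ for all $\nu$ with a finite first moment \cite{GRST}. The subscript $2$ refers to $c(x)=|x|^2/2$.

\begin{theorem}[main result: transportation inequalities]\label{thm:transport}
Assume that \eqref{eq:entfact} holds with some $\Lambda_1>1$, as it does under \eqref{eq:C}. If all components satisfy one of $\bT_c$, $\bTb_c^-$, $\bTb_c^+$ with constant $C$, then $\mix$ satisfies the same inequality with constant $q^q\Lambda_1^{q-1}C$.
\end{theorem}

This gives $\bTb_2^+$ when the $\chi^2$-divergences are bounded. It also holds under the other hypothesis used in \cite{AKS}, with the constant obtained there for $\bTb_2^-$.

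\begin{proposition}\label{prop:plus}
If all components satisfy $\bTb_2^+$ with constant $C$ and $\cTb_2(\mu_{\theta'}|\mu_\theta)\le D$ for all $\theta,\theta'$, then $\mix$ satisfies $\bTb_2^+$ with constant $\max\{2C,4D\}$.
\end{proposition}

In Corollary~\ref{cor:gauss}, concentration cannot be replaced by the convex log-Sobolev inequality, which is equivalent to $\bTb_2^-$ (Proposition~\ref{prop:convex}). We do not know whether $\bTb_2^-$ and $\bTb_2^+$ together would suffice.

\section{Proofs of the isoperimetric results}\label{sec:iso}

\subsection{Preliminaries: Gaussian estimates and heat kernels}

For $x\le0$ one has $\Phi(x)/\varphi(x)\le\min\{\sqrt{\pi/2},1/|x|\}$. Also $\Phi(x)\ge\varphi(|x|+1)$ for all $x$. Hence
\begin{equation}\label{eq:mills}
\Phi(x)\le\frac{3\varphi(x)}{1+|x|}\quad(x\le0),\qquad\Phi(x)\ge e^{-x^2-2}\quad(x\in\RR).
\end{equation}
We also use the standard bound $I(a)=I(1-a)\le a\sqrt{2\log(1/a)}$.

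The next fact is the local isoperimetric inequality of Bakry and Ledoux together with its reverse form; see \cite{BL} and \cite[Sections~8.5 and~8.6]{BGL}.

\begin{fact}\label{fact:BL}
In the setting of Corollary~\ref{cor:diffusion}, every transition probability $\delta_xP_t$ satisfies $\CI(\delta_xP_t)\le S_t^2$. For every Borel set $A$ such that $A$ and its complement have positive volume, the function $\Phi^{-1}(P_t\mathbf 1_A)$ is $1/\sigma_t$-Lipschitz.
\end{fact}

\subsection{Lemmas}

The first lemma reduces the problem to the real line.

\begin{lemma}\label{lem:reduction}
Assume \eqref{eq:a} and \eqref{eq:b}, and let $0<\mix(A)<1$. Then the function $w(\theta)=\Phi^{-1}(\mu_\theta(A))$ is finite and $1/\sigma$-Lipschitz, and
\[
\mix(A)=\int_\Theta\Phi(w)\,dm,\qquad\mix^+(A)\ge\frac1S\int_\Theta\varphi(w)\,dm .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:b}, if $\mu_\theta(A)$ equals $0$ or $1$ for one $\theta$, then it has that value for all $\theta$. This is excluded, so $w$ is finite, and it is Lipschitz by \eqref{eq:b} again. The first formula is the definition of $\mix$. Choose $r_n\to0^+$ along which the lower limit defining $\mix^+(A)$ is attained. Fatou's lemma and \eqref{eq:a} give
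\[
\mix^+(A)\ge\int_\Theta\liminf_n\frac{\mu_\theta(A^{r_n})-\mu_\theta(A)}{r_n}\,dm\ge\frac1S\int_\Theta I(\mu_\theta(A))\,dm .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:line}
Let $0<k\le1$ and $B\ge1$. Let $w$ be an integrable random variable such that $\PP(\pm(w-\EE w)\ge r)\le Be^{-r^2/(2k^2)}$ for both signs and all $r\ge0$. Put $J(x)=x\bigl(1+(1-k)\sqrt{\log(1/x)}\bigr)$ and $b=\EE\Phi(w)$. Then
\[
\EE\varphi(w)\ge\frac{J(\min\{b,1-b\})}{250B^3}.
\]
\end{lemma}

\begin{proof}
Replacing $w$ by $-w$ exchanges $b$ and $1-b$, so we may assume $t:=-\EE w\ge0$. Put $\xi=w+t$ and $y=\EE\varphi(w)$. We have
\[
v:=\EE\xi^2\le\int_0^\infty\min\{1,2Be^{-x/2}\}\,dx=2\log(2B)+2 .
\]
By Jensen's inequality,
\begin{equation}\label{eq:ylower}
y\ge\varphi(t)e^{-v/2}\ge\frac{\varphi(t)}{2eB}.
\end{equation}

Let $s=(1-k)t/2$. Then $t-s-k(t+s)=(1-k)^2t/2\ge0$. Using $s\le t$, the bound $(1+s)e^{-s^2}\le2$ and \eqref{eq:ylower}, we obtain
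\[
\PP(w\ge-s)=\PP(\xi\ge t-s)\le Be^{-(t+s)^2/2}\le\sqrt{2\pi}\,B\varphi(t)e^{-s^2}\le\frac{28B^2y}{1+s}.
\]
On the event $\{w<-s\}$ we have $\Phi(w)\le3\varphi(w)/(1+s)$ by \eqref{eq:mills}. Therefore
\[
b\le\frac{31B^2y}{1+s}.
\]

The second bound in \eqref{eq:mills} and Jensen's inequality give $\log(1/b)\le t^2+v+2\le t^2+9B^2$. Hence
\[
1+(1-k)\sqrt{\log(1/b)}\le1+2s+3B\le4B(1+s),
\]
and so $J(b)\le124B^3y$. This proves the lemma if $b\le1/2$. If $b>1/2$, then $J(1-b)\le1\le2J(b)$, which proves it in that case too.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:iso} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $w$ be the function from Lemma~\ref{lem:reduction}. Since $\pm\sigma w$ are $1$-Lipschitz, $w$ satisfies the assumption of Lemma~\ref{lem:line} under $m$, with $k=K/\sigma$. The two lemmas together give the first assertion. The second follows from $I(a)\le a\sqrt{2\log(1/a)}$ and $250\sqrt2\le360$.
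\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:gauss} and~\ref{cor:diffusion}]
For $\mu_\theta=N(\theta,\sigma^2\mathrm{Id})$, condition \eqref{eq:a} with $S=\sigma$ is the Gaussian isoperimetric inequality, and \eqref{eq:b} is the Neyman--Pearson lemma. Apply Theorem~\ref{thm:iso}, then \eqref{eq:chain} and Cheeger's inequality. For $\mu_\theta=\delta_\theta P_t$, use Fact~\ref{fact:BL} instead.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:collapse}]
The first three inequalities follow from \eqref{eq:chain}. Suppose that $C=C_{\bT_1}(\mu*\gamma_t)$ is finite. Apply Corollary~\ref{cor:gauss} to $\mu*\gamma_t$ with $K^2=C$, $B=1$ and $\sigma=2K$. It gives $\CI(\mu*\gamma_{t+4C})\le4\cdot720^2\,C$, which proves the last inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
We use the following result of \cite[Theorem~1.2]{AW}, in its moment form and combined with \cite{AS}: if the law of $Y$ has log-Sobolev constant at most $L^2$, then \eqref{eq:poly} holds for $Y$ with $L$ in place of $B^3K$.

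Let $Y=X+2KG$, where $G$ is an independent standard Gaussian vector. By Corollary~\ref{cor:gauss} and tensorization, $Y$ has log-Sobolev constant at most $(1440B^3K)^2$. Put $g=e^{-2K^2\Delta}f$. The exponential series terminates, so $g$ is a polynomial of degree at most $D$, and $\EE\,g(x+2KG)=f(x)$ for all $x$. Consequently $\EE[g(Y)|X]=f(X)$, and differentiation gives $\EE\nabla^kg(Y)=\EE\nabla^kf(X)$. By Jensen's inequality,
\[
\|f(X)-\EE f(X)\|_r\le\|g(Y)-\EE g(Y)\|_r ,
\]
and it remains to apply the quoted result to $g(Y)$.
\end{proof}

\section{Proof of entropy factorization}\label{sec:fact}

In this section $\mu=\mix$ and $p=\alpha/(\alpha-1)$. Note that $M\ge1$. If $m(U)\ge1/4$, we replace $\Delta_U$ by a measurable majorant that still satisfies \eqref{eq:C}. This majorant is finite $m$-almost everywhere.

\subsection{Preliminaries: change of measure}

For $\alpha=2$, the main step in the proof of \eqref{eq:logharnack} below is \cite[Lemma~1]{CCN}.

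\begin{lemma}\label{lem:change}
Let $m(U)\ge1/4$, $s>0$, $h\ge0$ and $\Delta_U(\theta)<\infty$. If $P(h^p)\le s$ on $U$, then
\begin{equation}\label{eq:harnack}
Ph(\theta)^p\le s\,e^{\Delta_U(\theta)} .
\end{equation}
If $h$ is bounded, $Ph\le s$ on $U$ and $Ph(\theta)>0$, then
\begin{equation}\label{eq:logharnack}
Ph(\theta)\log\frac{Ph(\theta)}s\le(p-1)\Ent_{\mu_\theta}(h)+Ph(\theta)\,\Delta_U(\theta).
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be a mixture of components indexed by $U$, with $D=D_\alpha(\mu_\theta\Vert\nu)<\infty$, and let $Z=d\mu_\theta/d\nu$. H\"older's inequality gives $\mu_\theta(h)^p\le e^D\nu(h^p)$. Taking the infimum over $\nu$ proves \eqref{eq:harnack}.

For the second assertion let $\pi=h\mu_\theta/\mu_\theta(h)$. By Jensen's inequality,
\[
s\ge\nu(h)\ge\mu_\theta(h)\,\pi(1/Z)\ge\mu_\theta(h)\,e^{-\pi(\log Z)} .
\]
The variational formula for entropy gives
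\[
(\alpha-1)\,\pi(\log Z)\le H(\pi|\mu_\theta)+\log\mu_\theta(Z^{\alpha-1})=\frac{\Ent_{\mu_\theta}(h)}{\mu_\theta(h)}+(\alpha-1)D .
\]
Combine the two displays, use $1/(\alpha-1)=p-1$, and take the infimum over $\nu$.
\end{proof}

By a limit, \eqref{eq:harnack} holds for $s=0$ as well.

\subsection{Lemmas}

We first bound the conductance of the chain that samples $\theta$ given $x$ and then resamples $x$ from $\mu_\theta$.

\begin{lemma}\label{lem:conductance}
Assume \eqref{eq:C} and put $\eps=2^{-p-5}M^{-1/\lambda}$. If $a=\mu(A)\le1/2$, then
\[
Q(A):=\int_\Theta\mu_\theta(A)\bigl(1-\mu_\theta(A)\bigr)\,dm(\theta)\ge\eps a .
\]
\end{lemma}

\begin{proof}
Write $Q=Q(A)$ and $u=P\mathbf 1_A$, and let $W=\{u>1/2\}$. We may assume $Q<a/16$. Both $\int_{W^c}u\,dm$ and $\int_W(1-u)\,dm$ are at most $2Q$, so
\[
\frac a2\le a-2Q\le m(W)\le a+2Q\le\frac9{16}.
\]
Markov's inequality gives $m(W^c\cap\{u>16Q\})\le1/8$. Hence $U=\{u\le16Q\}$ has measure at least $5/16$. By \eqref{eq:harnack} with $h=\mathbf 1_A$, we have $1\le2^{p+4}Qe^{\Delta_U}$ almost everywhere on $W$. Therefore
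\[
\frac a2\le m(W)\le(2^{p+4}Q)^\lambda M .
\]
Since $(a/2)^{1/\lambda}\ge a/2$, the claim follows.
\end{proof}

The next lemma controls the large values of $Ph$. Its error term is linear in the mass of $h$, which will let us remove the defect in the entropy inequality. Put $\psi(t)=t\log_+t$.

\begin{lemma}\label{lem:large}
Assume \eqref{eq:C}. If $h\ge0$ is bounded and $\delta=\mu(h)\le1$, then
\[
\Bigl(p-\frac1\lambda\Bigr)\int_\Theta\psi(Ph)\,dm\le(p-1)\,\mu(\psi(h))+\delta\,(1+\log2M).
\]
\end{lemma}

\begin{proof}
We may assume $\delta>0$. Put $w=Ph$ and $U=\{w\le2\delta\}$, so that $m(U)\ge1/2$. Consider a point $\theta$ where $w>1$ and $\Delta_U<\infty$. There $\Ent_{\mu_\theta}(h)\le P\psi(h)-w\log w$, so \eqref{eq:logharnack} yields
\[
p\,w\log w\le(p-1)P\psi(h)+w\log(2\delta)+w\Delta_U .
\]
Young's inequality $xy\le x\log x+e^y$, with $x=wM/\delta$ and $y=\lambda\Delta_U$, gives
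\[
\lambda w\Delta_U\le w\log\frac{wM}\delta+\frac\delta M\,e^{\lambda\Delta_U}.
\]
Since $(1-1/\lambda)\log\delta\le0$, it follows that
\[
\Bigl(p-\frac1\lambda\Bigr)\psi(w)\le(p-1)P\psi(h)+w\log(2M)+\frac\delta M\,e^{\lambda\Delta_U}.
\]
This is trivially true where $w\le1$. Integrate it, using $m(w)=\delta$ and \eqref{eq:C}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fact} and Corollary~\ref{cor:metric}}

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
\textsc{Step 1:} Variance, $\alpha<2$. We use the Cheeger argument of \cite{LS}. Let $\Pi=\int\mu_\theta\otimes\mu_\theta\,dm$. Suppose first that $g\ge0$ and $\mu(g>0)\le1/2$. By Lemma~\ref{lem:conductance},
\[
\int|g(x)^2-g(y)^2|\,d\Pi=2\int_0^\infty Q(\{g^2>s\})\,ds\ge2\eps\,\mu(g^2).
\]
Since $\int(g(x)+g(y))^2d\Pi\le4\mu(g^2)$, the Cauchy--Schwarz inequality gives
\[
\int(g(x)-g(y))^2d\Pi\ge\eps^2\mu(g^2).
\]
For general $g$, subtract a median and add these inequalities for $g_+$ and $g_-$. We get $2\int\Var_{\mu_\theta}(g)\,dm\ge\eps^2\Var_\mu(g)$, which is \eqref{eq:varfact}.

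\textsc{Step 2:} Variance, $\alpha\ge2$. As $D_2\le D_\alpha$, we may use \eqref{eq:harnack} with exponent $2$. Put $\mathcal V=\int\Var_{\mu_\theta}(g)\,dm$ and let $z$ be a median of $Pg$. The set
\[
U=\{\theta:\ Pg(\theta)\le z,\ \Var_{\mu_\theta}(g)\le4\mathcal V\}
\]
has measure at least $1/4$, and $P((g-z)_+^2)\le4\mathcal V$ on $U$. Hence $(Pg-z)_+^2\le4\mathcal Ve^{\Delta_U}$ almost everywhere. Treating $-g$ in the same way, we obtain $\Var_m(Pg)\le8M^{1/\lambda}\mathcal V$. The variance version of \eqref{eq:decomp} now gives \eqref{eq:varfact}.

\textsc{Step 3:} Entropy of bounded functions. Let $\Psi(t)=t\log t-t+1$. For $t\ge0$ we have
\begin{gather}
(t-2)_+\le2(\sqrt t-1)^2,\qquad\psi((t-2)_+)\le\Psi(t)+(t-2)_+,\label{eq:el1}\\
(\sqrt t-1)^2\le\Psi(t)\le\psi((t-2)_+)+16(\sqrt t-1)^2 .\label{eq:el2}
\end{gather}
The first inequality in \eqref{eq:el1} reduces to $(\sqrt t-2)^2\ge0$. The second is trivial for $t\le3$ and follows by differentiation for $t\ge3$. The lower bound in \eqref{eq:el2} follows from $\log\sqrt t\ge1-1/\sqrt t$. For the upper bound, use $\Psi(t)\le(t-1)^2$ when $t\le9$. When $t\ge9$, the function $\psi(t-2)-\Psi(t)$ is increasing and is positive at $9$.

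Let $f\ge0$ be bounded, with $\mu(f)=1$. Put
\[
\mathcal E=\int\Ent_{\mu_\theta}(f)\,dm,\quad V=\mu\bigl((\sqrt f-1)^2\bigr),\quad h=(f-2)_+,\quad\delta=\mu(h).
\]
By \eqref{eq:el1}, $\delta\le\min\{1,2V\}$ and $\mu(\psi(h))\le\Ent_\mu(f)+\delta$. By Jensen's inequality, $(Pf-2)_+\le Ph$ and $m((\sqrt{Pf}-1)^2)\le V$. So \eqref{eq:el2} gives
\[
\Ent_m(Pf)=m(\Psi(Pf))\le m(\psi(Ph))+16V .
\]
Lemma~\ref{lem:large} therefore implies
\begin{align*}
\Bigl(p-\frac1\lambda\Bigr)\Ent_m(Pf)&\le(p-1)\Ent_\mu(f)+\delta(p+\log2M)+16pV\\
&\le(p-1)\Ent_\mu(f)+20(p+\log M)V .
\end{align*}
Since $\Ent_m(Pf)=\Ent_\mu(f)-\mathcal E$, we arrive at
\begin{equation}\label{eq:almost}
\Bigl(1-\frac1\lambda\Bigr)\Ent_\mu(f)\le p\,\mathcal E+20(p+\log M)V .
\end{equation}

It remains to bound $V$. As $\mu(\sqrt f)\le1$, we have $V=2(1-\mu(\sqrt f))\le2\Var_\mu(\sqrt f)$. The lower bound in \eqref{eq:el2} gives $\Var_{\mu_\theta}(\sqrt f)\le\Ent_{\mu_\theta}(f)$. Thus $V\le2\Lambda_0\mathcal E$ by \eqref{eq:varfact}, and \eqref{eq:almost} yields \eqref{eq:entfact}.

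\textsc{Step 4:} General $f$. Recall that $\Ent_\nu(f)=\inf_{z>0}\nu(z\Psi(f/z))$. The integrand does not increase when $f$ and $z$ are both truncated at a level $j$. Hence $\Ent_{\mu_\theta}(f\wedge j)\le\Ent_{\mu_\theta}(f)$. Apply Step~3 to $f\wedge j$, let $j\to\infty$, and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
Let $m(U)\ge1/4$ and $u=\rho(\cdot,U)$. Since $u=0$ on $U$, concentration of $-u$ gives $m(u)\le r_0:=K\sqrt{2\log4B}$. Thus $m(u\ge r_0+r)\le Be^{-r^2/(2K^2)}$ for $r\ge0$. By \eqref{eq:renyi}, $\Delta_U\le b+\alpha u^2/(2\sigma^2)$. Choose $\lambda>1$ with $\lambda\alpha K^2<\sigma^2$. Integrating the tail bound gives \eqref{eq:C}, with $M$ depending only on $\alpha,b,B,\lambda$ and $K/\sigma$.
\end{proof}

\section{Proofs of the transportation inequalities}\label{sec:transport}

We again write $\mu=\mix$.

\subsection{Preliminaries: duality}

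For $t>0$ let $Q_tf(x)=\inf_y\{f(y)+t\,c((x-y)/t)\}$, and let $Q_0f=f$. Let $\mathcal F$ be the class of Lipschitz functions bounded from below, and let $\mathcal F_{\mathrm{cvx}}$ consist of its convex members. Both classes are preserved by $Q_t$. Moreover $Q_sQ_t=Q_{s+t}$, and $Q_tf$ is nonincreasing in $t$.

For measures with finite first moments, Kantorovich duality \cite{Vil} and its barycentric version \cite[Theorem~2.11]{GRST} state that
\[
\cT_c(\nu,\nu')=\sup_{f\in\mathcal F}\{\nu(Q_1f)-\nu'(f)\},\qquad
\cTb_c(\nu'|\nu)=\sup_{f\in\mathcal F_{\mathrm{cvx}}}\{\nu(Q_1f)-\nu'(f)\}.
\]
If $\nu=F\mu$ has finite entropy and a finite first moment, then the normalizations of $(F\wedge j)\mu$ converge to $\nu$ on Lipschitz functions, and their entropies converge to $H(\nu|\mu)$. It therefore suffices to prove the transportation inequalities when $F$ is bounded.

For such $\nu$ define $m'=(PF)\,m$ and $\nu_\theta=F\mu_\theta/PF(\theta)$, the latter for $m'$-almost all $\theta$. Then $\nu=\int\nu_\theta\,dm'$. Put
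\[
R\nu=\int\mu_\theta\,dm'(\theta).
\]
The density of $R\nu$ with respect to $\mu$ is at most $\sup F$, and $H(R\nu|\mu)\le H(m'|m)$ by data processing.

\begin{lemma}\label{lem:step}
Let $0<t\le1$ and put $G=Ct^{1-q}\bigl(H(\nu|\mu)-H(m'|m)\bigr)$. If the components satisfy $\bT_c$ (respectively $\bTb_c^-$) with constant $C$, then
\[
\nu(Q_tf)-R\nu(f)\le G\qquad\text{for }f\in\mathcal F\text{ (respectively }f\in\mathcal F_{\mathrm{cvx}}).
\]
If they satisfy $\bTb_c^+$ with constant $C$, then $R\nu(Q_tf)-\nu(f)\le G$ for $f\in\mathcal F_{\mathrm{cvx}}$.
\end{lemma}

\begin{proof}
By \eqref{eq:growth}, $Q_tf\le t^{1-q}Q_1(t^{q-1}f)$. In the first two cases duality gives
\[
\nu_\theta(Q_tf)-\mu_\theta(f)\le Ct^{1-q}H(\nu_\theta|\mu_\theta).
\]
In the third case the same holds with $\nu_\theta$ and $\mu_\theta$ exchanged on the left-hand side. Integrate with respect to $m'$, and note that $\int H(\nu_\theta|\mu_\theta)\,dm'=H(\nu|\mu)-H(m'|m)$ by \eqref{eq:decomp}.
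\end{proof}

\subsection{Proof of Theorem~\ref{thm:transport} and Proposition~\ref{prop:plus}}

The first proof is a discrete-time analogue of the argument of Otto and Villani \cite{OV}: we add up transport costs along a flow that dissipates entropy.

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Put $\eta=1-1/\Lambda_1$, $\nu_k=R^k\nu$ and $H_k=H(\nu_k|\mu)$. By \eqref{eq:decomp} and \eqref{eq:entfact}, $H(m'|m)\le\eta H(\nu|\mu)$. Hence $H_k\le\eta^kH_0$. The densities of the $\nu_k$ are uniformly bounded, so Pinsker's inequality implies $\nu_k(g)\to\mu(g)$ for all $g\in L^1(\mu)$.

Let $\beta=\eta^{1/q}$, $t_k=(1-\beta)\beta^k$ and $w_k=t_k^{1-q}$. The sequence $(w_k)$ is increasing. Summation by parts gives, for every $n$,
\begin{align*}
\sum_{k<n}w_k(H_k-H_{k+1})&\le w_0H_0+\sum_{k\ge1}(w_k-w_{k-1})H_k\le(1-\eta)H_0\sum_{k\ge0}w_k\eta^k\\
&=\frac{1-\eta}{(1-\beta)^q}\,H_0\le q^q\Lambda_1^{q-1}H_0,
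\end{align*}
where we used $1-\eta\le q(1-\beta)$.

For $\bT_c$ and $\bTb_c^-$, apply Lemma~\ref{lem:step} to $\nu_k$, the time $t_k$ and the function $Q_{\beta^{k+1}}f$. This gives
\[
\nu_k(Q_{\beta^k}f)-\nu_{k+1}(Q_{\beta^{k+1}}f)\le Cw_k(H_k-H_{k+1}).
\]
Sum over $k<n$, use $Q_{\beta^n}f\le f$, and let $n\to\infty$. We obtain $\nu(Q_1f)-\mu(f)\le q^q\Lambda_1^{q-1}CH_0$.

For $\bTb_c^+$, apply the lemma to $Q_{1-\beta^k}f$ instead:
\[
\nu_{k+1}(Q_{1-\beta^{k+1}}f)-\nu_k(Q_{1-\beta^k}f)\le Cw_k(H_k-H_{k+1}).
\]
Sum, use $Q_{1-\beta^n}f\ge Q_1f$, and let $n\to\infty$ to get $\mu(Q_1f)-\nu(f)\le q^q\Lambda_1^{q-1}CH_0$. In each case duality completes the proof.
\end{proof}

The next proof is a dual form of the use of Marton's coupling \cite{Mar} in \cite{AKS}.

\begin{proof}[Proof of Proposition~\ref{prop:plus}]
Let $f\in\mathcal F_{\mathrm{cvx}}$ and $g=Q_{1/2}f$. By convexity, for $s\in[0,1]$ and all $x,y$,
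\[
Q_1f(x)=Q_{1/2}g(x)\le(1-s)g(x)+sg(y)+s^2|x-y|^2 .
\]
Take $x=X$ and $y=\EE[X'|X]$, where $(X,X')$ is a coupling of $\mu_\theta$ and $\mu_{\theta'}$. Apply Jensen's inequality, then optimize over the coupling and over $\theta'$. This gives
\[
\mu_\theta(Q_1f)\le(1-s)Pg(\theta)+s\inf_\Theta Pg+2Ds^2 .
\]
Choose $s=(1-PF(\theta))_+$ and integrate with respect to $m$. Since $(1-s)m=m\wedge m'$, the first two terms contribute at most $m'(Pg)=R\nu(g)$. Since $(1-t)_+^2\le2\Psi(t)$, the third contributes at most $4D\,H(m'|m)$. Finally, Lemma~\ref{lem:step} with $t=1/2$ and $q=2$ bounds $R\nu(g)$. Altogether,
\[
\mu(Q_1f)-\nu(f)\le2C\bigl(H(\nu|\mu)-H(m'|m)\bigr)+4D\,H(m'|m).
\]
The right-hand side is at most $\max\{2C,4D\}H(\nu|\mu)$.
\end{proof}

\appendix

\section{Counterexamples}\label{sec:examples}

Two-point mixtures were used for similar purposes in \cite{CM,BJPR}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
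For $\eps\in(0,1/4)$ let $\mu=(1-\eps)\delta_0+\eps\delta_r$, where
\[
r^2=\frac{2K^2\ell}{1-2\eps},\qquad\ell=\log\frac{1-\eps}\eps .
\]
The Kearns--Saul inequality \cite{BK} states that $\log\EE e^{s(\xi-\eps)}\le(1-2\eps)s^2/(4\ell)$ for a Bernoulli variable $\xi$ with mean $\eps$. Hence $C_{\bT_1}(\mu)\le K^2$. We let $\eps\to0$, so that $r\to\infty$ and $\eps r\to0$.

The measure $\nu=\mu*\gamma_1$ has density $(1-\eps)\varphi(y)+\eps\varphi(y-r)$. The two terms are equal at $y_0=r+u$, where
\[
u=\frac r2\Bigl(\frac{1-2\eps}{K^2}-1\Bigr).
\]
On $[y_0,\infty)$ the density lies between $\eps\varphi(y-r)$ and $2\eps\varphi(y-r)$. Put
\[
h(y)=\min\{1,(1+u_+)(y-y_0)_+\}.
\]
Since $\nu(h\ne0)\le2\eps$, we have $\Var_\nu(h)\ge(1-2\eps)\nu(h^2)$ and $\Ent_\nu(h^2)\ge\log(1/(2\eps))\,\nu(h^2)$.

If $K>1$, then $u\to-\infty$. So $\nu(h'^2)=o(\eps)$, while $\nu(h^2)\ge\eps/2$ for small $\eps$. Thus $\CP(\nu)\to\infty$.

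If $K\le1$, then $u\ge-1$ for small $\eps$. With universal constants $c_1,c_2>0$,
\[
\nu(h'^2)\le c_1(1+u_+)\eps\varphi(u),\qquad\nu(h^2)\ge\frac{c_2\,\eps\varphi(u)}{1+u_+}.
\]
Therefore $\CLS(\nu)$ is at least a universal multiple of $\log(1/(2\eps))/(1+u_+)^2$. This ratio tends to infinity if $K=1$, and to $2K^2/(1-K^2)^2$ if $K<1$.
\end{proof}

\begin{remark}\label{rem:lambda}
Let $0<\lambda<1$. Let $\mu_0$ and $\mu_1$ be uniform on $[0,1]$ and $[0,\delta]$, and let $m(\{1\})=\delta^\lambda<1/4$. Every $U$ with $m(U)\ge1/4$ contains $0$, and $D_\alpha(\mu_1\Vert\mu_0)=\log(1/\delta)$. So \eqref{eq:C} holds with $M=2$. For $f=g=\mathbf 1_{[0,\delta]}$ and $\delta\to0$, the left-hand sides of \eqref{eq:varfact} and \eqref{eq:entfact} exceed the integrals on the right by a factor of order $\delta^{\lambda-1}$.
\end{remark}

The last example is a variant of the measure in \cite[Appendix~B]{AKS}.

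\begin{proposition}\label{prop:convex}
Let $\beta_d=\eps\delta_0+(1-\eps)\gamma_1$ on $\RR^d$, with $\eps=1/(d+1)$. Then
\[
\Ent_{\beta_d}(e^f)\le\frac52\int|\nabla f|^2e^f\,d\beta_d
\]
for every smooth convex Lipschitz function $f$. However, for every fixed $\sigma>0$, $\CP(\beta_d*\gamma_{\sigma^2})\to\infty$ as $d\to\infty$.
\end{proposition}

\begin{proof}
Normalize $f$ by $\gamma_1(e^f)=1$. Put $\pi=e^f\gamma_1$, $J=\pi(|\nabla f|^2)$ and $u=\pi(\langle x,\nabla f\rangle)$. By Jensen's inequality, $\pi(f)\ge0$, and convexity of $f$,
\[
0\le-f(0)\le\pi(f)-f(0)\le u .
\]
Integration by parts gives $\pi(|x|^2)=d+u$. So $u^2\le J(d+u)$, and hence $\min\{1,u^2\}\le(d+1)J$. Since $\Psi(e^{-v})\le\min\{1,v^2\}$ for $v\ge0$, the Gaussian log-Sobolev inequality yields
\[
\Ent_{\beta_d}(e^f)\le\beta_d(\Psi(e^f))\le\frac{1-\eps}2J+\eps(d+1)J\le\frac52(1-\eps)J .
\]
This proves the first assertion.

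The two components of $\beta_d*\gamma_{\sigma^2}$ concentrate near the spheres of radii $\sigma\sqrt d$ and $\sqrt{(1+\sigma^2)d}$. Let $r_d$ be the average of these radii, and let $h(y)=\min\{1,(|y|-r_d)_+\}$. By Gaussian concentration, the variance of $h$ is at least $1/(2d)$ for large $d$, while its Dirichlet energy is exponentially small in $d$.
\end{proof}

\end{document}
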